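\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\M{\mathbb{M}}
\newcommand\K{\mathbb{K}}
\newcommand\cO{\mathcal{O}}
\newcommand\cN{\mathcal{N}}
\newcommand\fB{\mathfrak{B}}
\newcommand\fH{\mathfrak{H}}
\newcommand\GL{{\operatorname{GL}}}

\begin{document}
\title{Isomorphisms of Full Free Products of $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two full free products of unital Kirchberg algebras are isomorphic if and only if they have the same number of factors and are unitally $KK$-equivalent. In contrast, a full free product of AF algebras, or of classifiable simple algebras of tracial rank zero, determines each of its factors.
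\end{abstract}

\maketitle

\section{Introduction and Definitions}

Full free products of $C^*$-algebras have been studied since the early papers of Avitzour (\cite{A82}) and Cuntz (\cite{C82}). This paper is about the problem of deciding when two of them are isomorphic. We begin with the definitions.

\begin{defi}
The full free product $A_1*\dots*A_m$ of unital $C^*$-algebras $A_1,\dots,A_m$ is the universal $C^*$-algebra generated by copies of them with a common unit. The product of $k$ copies of $A$ is denoted by $A^{*k}$, and $A^{*0}=\C$.
\end{defi}

\begin{defi}
A Kirchberg algebra will mean a unital, separable, nuclear, simple, purely infinite $C^*$-algebra. The Universal Coefficient Theorem (UCT) is not assumed. Separable unital $C^*$-algebras $A$ and $A'$ are unitally $KK$-equivalent if an invertible element of $KK(A,A')$ takes $[1_A]$ to $[1_{A'}]$.
\end{defi}

\begin{example}
Let $s_1,s_2$ and $t_1,t_2$ be the generators of the two Cuntz algebras in $\cO_2*\cO_2$. Then $u=t_1s_1^*+t_2s_2^*$ is a unitary and $t_i=us_i$. This gives the familiar isomorphism $\cO_2*\cO_2\cong\cO_2*C(\T)$.
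\end{example}

For groups the problem is answered by Kurosh's theorem: a free product determines its freely indecomposable factors. Ozawa (\cite{O06}) proved the first theorem of this kind for II$_1$ factors, and a general version is due to Houdayer and Ueda (\cite{HU16}). Reduced free products of nuclear $C^*$-algebras behave in the opposite way. After the isomorphism theorems of Hirshberg and Phillips (\cite{HP26}) and Shlyakhtenko (\cite{S26}), Elliott, Li and Niu (\cite{ELN26}) classified by the Elliott invariant the tracial reduced free products of nuclear UCT algebras, two of which contain Haar unitaries.

For full free products the $KK$-theory is known, by the work of Thomsen (\cite{T03}) and of Fima and Germain (\cite{FG20}). But these algebras are as a rule neither simple nor exact, and their nonstable $K$-theory is irregular. Indeed, it was shown recently in \cite{K1} that $\cO_\infty*\cO_\infty$ is not $K_1$-injective, which answers a question of Blanchard, Rohde and R{\o}rdam (\cite{BRR08}). As far as we know, it has not been decided even whether $\cO_\infty^{*2}$ and $\cO_\infty^{*3}$ are isomorphic. Our aim is to find the form which the following theorem of Kirchberg and Phillips takes for full free products.

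\begin{thm}[\cite{K94}, \cite{P00}]\label{KP}
Unitally $KK$-equivalent Kirchberg algebras are isomorphic.
\end{thm}

\section{Preliminaries and Statement of the Main Result}

Let $C$ be a unital $C^*$-algebra. A \emph{projection over} $C$ is a projection in some $\M_N(C)$. A \emph{morphism} $g:p\to q$ between two such projections is a matrix over $C$ with $g=qgp$. Thus $p$ and $q$ are isomorphic exactly when they are Murray--von Neumann equivalent, written $p\sim q$. The monoid of equivalence classes is $V(C)$. A homotopy of isomorphisms $p\to q$ is a norm continuous path of such isomorphisms. A homotopy equivalence of unital $C^*$-algebras is automatically unital, because a projection homotopic to $1$ equals $1$.

The next facts will be used without further reference.

\begin{prop}[\cite{C81}, see also Section 4.1 of \cite{R02}]
Full, properly infinite projections over $C$ with the same class in $K_0(C)$ are equivalent.

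If $C$ is simple and purely infinite, then every class in $K_0(C)$ contains a nonzero projection of $C$. Every nonzero projection $p$ over $C$ is full and properly infinite, and any projection is equivalent to a proper subprojection of $p$. The natural map from the homotopy classes of automorphisms of $p$ to $K_1(C)$ is bijective.
\end{prop}

\begin{thm}[Theorem 2.7 of \cite{T03}, see also \cite{FG20}]\label{MV}
Let $C_0$ be a finite dimensional unital $C^*$-subalgebra of the separable unital $C^*$-algebras $C_1$ and $C_2$. For each separable $Y$ the inclusions induce a cyclic exact Mayer--Vietoris sequence
$$\to KK^*(Y,C_0)\to KK^*(Y,C_1)\oplus KK^*(Y,C_2)\to KK^*(Y,C_1*_{C_0}C_2)\to .$$
\end{thm}

Let $\mathcal F$ be the class of unital separable $C^*$-algebras, other than $\C$, which are either AF, or else simple, nuclear, of tracial rank zero and satisfy the UCT. It contains all finite dimensional $C^*$-algebras except $\C$, the UHF algebras and the irrational rotation algebras. Its members have real rank zero and stable rank one. An AF algebra with a simple ordered $K_0$-group is also of the second kind, so the theorems of Elliott and Lin can be stated together.

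\begin{thm}[\cite{E76}, \cite{L04}]\label{EL}
The algebras in $\mathcal F$ are classified by $(K_0,K_0^+,[1],K_1)$.
\end{thm}

Our main result is the following.

\begin{thm}\label{main}
Let $A=A_1*\dots*A_m$ and $A'=A'_1*\dots*A'_n$.

(I) Suppose that $A_1$ and $A_1'$ are Kirchberg algebras and that each of the other factors is a Kirchberg algebra or $C(\T)$. Then
$$A\cong D*\cO_\infty^{*(m-1)}$$
for a Kirchberg algebra $D$, unique up to isomorphism. The following are equivalent:
\begin{enumerate}
\item $A\cong A'$;
\item $A$ and $A'$ are homotopy equivalent;
\item $m=n$, and $A$ and $A'$ are unitally $KK$-equivalent.
\end{enumerate}

(II) Suppose that each factor belongs to $\mathcal F$ or is $C(\T)$. Then (1) and (2) are equivalent to:
\begin{enumerate}
\item[(3$'$)] $m=n$, and after a renumbering $A_i\cong A_i'$ for all $i$.
\end{enumerate}
\end{thm}

\begin{example}
The algebras $\cO_\infty^{*m}$, $m\ge1$, are mutually nonisomorphic, although all of them are unitally $KK$-equivalent to $\C$.

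The algebras $\M_2*\M_{15}$ and $\M_5*\M_6$ are both unitally $KK$-equivalent to $\M_{30}$. By (II) they are not isomorphic, while by (I)
$$\M_2(\cO_\infty)*\M_{15}(\cO_\infty)\cong \M_5(\cO_\infty)*\M_6(\cO_\infty).$$
\end{example}

{\em Note:} The theorem does not cover products having both a Kirchberg factor and a factor from $\mathcal F$, or products of projectionless simple algebras.

The isomorphisms are constructed in Section 3. Section 4 provides the tools for telling free products apart, and the proof is finished in Section 5.

\section{Beginning of the Proof - The Case of Two Factors}

We will describe a free product by generators and relations and then change the relations. The following is the $C^*$-version of a construction of Bergman (\cite{B74}). For finite dimensional $B$ it gives, up to Morita equivalence, the separated graph algebras of Ara and Goodearl (\cite{AG11}).

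\begin{defi}
Let $B$ be a unital $C^*$-algebra and let $s_e,t_e$, $1\le e\le r$, be nonzero projections over $B$. We denote by
$$\fB=B\langle s_1\approx t_1,\dots,s_r\approx t_r\rangle$$
the universal $C^*$-algebra generated by a unital copy of $B$ and the entries of matrices $u_e$ with $u_e^*u_e=s_e$ and $u_eu_e^*=t_e$.
\end{defi}

A representation of $\fB$ consists of a representation of $B$ and, for each $e$, a unitary from the range of $s_e$ onto the range of $t_e$. In a faithful representation of large infinite multiplicity these ranges have the same dimension, so $B\subset\fB$. The universal properties give $B\langle1\approx1\rangle=B*C(\T)$ and
\begin{equation}\label{matrix}
(A_1\oplus\dots\oplus A_m)\langle 1_1\approx1_2,\dots,1_1\approx1_m\rangle\cong\M_m(A_1*\dots*A_m).
\end{equation}
Here $1_i$ is the unit of $A_i$, the algebra $A_i$ sits in the $i$-th diagonal corner, and the adjoined elements are the matrix units $e_{i1}$.

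\begin{lemma}\label{formal}
(i) Suppose that $t_1\sim t_1'$ in the algebra defined by the relations with $e\neq1$, where $t_1'$ is a projection over $B$. Then replacing $t_1$ by $t_1'$ changes $\fB$ only by an isomorphism which is the identity on $B$.

(ii) If $p\in B$ is a projection with $s_e,t_e\le p$ for all $e$, then $p\fB p=(pBp)\langle s_1\approx t_1,\dots,s_r\approx t_r\rangle$.

(iii) For separable $B$ and $Y$ there is a cyclic exact sequence
$$\to KK^*(Y,\C^r)\to KK^*(Y,B)\to KK^*(Y,\fB)\to ,$$
in which the first map is given by the classes $[s_e]-[t_e]\in KK(\C,B)$ and the second by the inclusion.
\end{lemma}

\begin{proof}
(i) If $v$ implements $t_1\sim t_1'$, replace the generator $u_1$ by $vu_1$.

(ii) The canonical map into $p\fB p$ is onto, because $u_e=pu_ep$. It is injective, because each representation of $pBp$ is the compression by $p$ of a representation of $B$, namely the induced one.

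(iii) By (i) we may assume that the $s_e,t_e$ are mutually orthogonal projections in $\M_N(B)$ whose sum is not $1$. Then
$$\M_N(\fB)=\M_N(B)*_{\C^{2r+1}}(\M_2^{\oplus r}\oplus\C).$$
The inclusion $\C^{2r+1}\to\M_2^{\oplus r}\oplus\C$ is a split epimorphism in $KK$, and its kernel is the copy of $\C^r$ given by the classes $[s_e]-[t_e]$. Cancel the complementary summand in Theorem \ref{MV}.
\end{proof}

Part (i) is a Tietze transformation; such moves are studied in the algebraic setting in \cite{Pr24}. To use it we need presentations of arbitrary Kirchberg algebras. They come from the next lemma, which is a variant of Kumjian's construction (\cite{Ku04}) of Kirchberg algebras as Pimsner algebras.

\begin{lemma}\label{model}
Let $E=E_1\oplus\dots\oplus E_r$, where $E_i$ is a separable, nuclear, unital $C^*$-algebra of operators on a separable infinite dimensional Hilbert space $\fH_i$ and contains $\K(\fH_i)$. Let $e_i\in\K(\fH_i)$ be a rank one projection, and let $x_i$ be a projection over $E$ with a subprojection equivalent to $1_E$. Then $C=E\langle x_1\approx e_1,\dots,x_r\approx e_r\rangle$ is a Kirchberg algebra.
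\end{lemma}

\begin{proof}
Square brackets will denote closed linear spans. Let $\fH=\bigoplus\fH_i$ and let $\omega_i$ be a unit vector in the range of $e_i$. Each $u_i$ is a row, and
$$u_i^*bu_j=\delta_{ij}\langle b\omega_i,\omega_i\rangle x_i\qquad(b\in E).$$
Let $X\subset C$ be the closed span of the elements $bu_ic$, where $b\in E$ and $c$ is a column over $E$. Then $EXE\subset X$ and $X^*X\subset E$. Hence $C$ is a quotient of the Toeplitz--Pimsner algebra of $X$, which is nuclear because $E$ is (Theorem 4.6.25 of \cite{BO08}). Clearly $C$ is separable and infinite dimensional. It remains to find, for every nonzero $a\ge0$ in $C$, an element $z$ with $z^*az$ invertible.

Choose columns $c_i$ over $E$ with $c_i^*c_i=1$ and $c_ic_i^*\le x_i$. For $\xi=(\xi_i)\in\fH$ put $\ell(\xi)=\sum_i\theta_{\xi_i,\omega_i}u_ic_i\in X$, where $\theta_{\xi_i,\omega_i}=\langle\,\cdot\,,\omega_i\rangle\xi_i$. Then
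$$b\ell(\xi)=\ell(b\xi),\qquad \ell(\xi)^*\ell(\eta)=\langle\eta,\xi\rangle1,\qquad (bu_ic)^*\ell(\xi)=\langle\xi,b\omega_i\rangle c^*c_i .$$
In particular,
\begin{equation}\label{weak}
\|y^*\ell(\eta_k)\|\to0\quad\text{if } y\in X \text{ and }\eta_k\to0\text{ weakly in }\fH .
\end{equation}

Define an increasing sequence of $C^*$-algebras by $F_0=E$ and $F_n=E+[XF_{n-1}X^*]$. Then $F_n$ acts by left multiplication on the Hilbert $E$-module $[X^n]$, where $X^0=E$. We show by induction that this action is faithful. Let $n\ge 1$, $f\in F_n$ and $fX^n=0$. For $y\in X$ the element $y^*f^*fy\in F_{n-1}$ annihilates $X^{n-1}$, so $fX=0$. Write $f=b+f'$ with $b\in E$ and $f'\in[XF_{n-1}X^*]$. By \eqref{weak}, $\ell(b\eta_k)=-f'\ell(\eta_k)\to0$ for every weakly null sequence. Thus $b\in\bigoplus\K(\fH_i)\subset[XX^*]$. Now $f\in[XF_{n-1}X^*]$ and $fX=0$, whence $ff^*=0$.

Let $\Phi$ be the faithful conditional expectation obtained by averaging over the automorphisms $u_i\mapsto\lambda u_i$, $\lambda\in\T$. We may assume $\|\Phi(a)\|=1$. Choose $n$ and a self-adjoint $a_0$ in the span of the sets $X^k(X^*)^l$, $k,l\le n$, with $\|a-a_0\|<\frac14$. The spectrum of $\Phi(a_0)\in F_n$ meets $(\frac34,\infty)$. By faithfulness the same is true for $\zeta^*\Phi(a_0)\zeta\in E$, for some $\zeta\in[X^n]$ of norm one. Hence there is a unit vector $\xi\in\fH$ with $\mu=\langle\zeta^*\Phi(a_0)\zeta\,\xi,\xi\rangle>\frac34$, and
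$$\ell(\xi)^*\zeta^*a_0\zeta\ell(\xi)=\mu1+\sum_{d=1}^n(y_d+y_d^*),\qquad y_d\in[X^d].$$
Let $(\eta_k)$ be an orthonormal sequence and $z=\zeta\ell(\xi)\ell(\eta_k)$. By \eqref{weak}, $\|z^*az-\mu1\|<\frac12$ for large $k$, so $z^*az$ is invertible.
\end{proof}

\begin{prop}\label{two}
Let $A_1$ be a Kirchberg algebra and let $A_2$ be a Kirchberg algebra or $C(\T)$. Then $A_1*A_2\cong D*\cO_\infty$ for some Kirchberg algebra $D$.
\end{prop}

\begin{proof}
Suppose first that $A_2$ is a Kirchberg algebra. Represent $A_1$ and $A_2$ unitally on $\ell^2$. Let $\mathcal T_0$ be the ideal of the Toeplitz algebra consisting of the operators whose symbol vanishes at $1$. It contains $\K$ and is $KK$-equivalent to $0$. Put
$$E_1=\mathcal T_0\otimes\K+1\otimes A_1,\qquad E_2=\K+A_2,\qquad E_3=\K+\C1 .$$
These algebras are as in Lemma \ref{model}. In this proof $1_i$ is the unit of $E_i$, and $e_i\in E_i$ is a rank one projection. Each $E_i$ is a split extension. Therefore $A_1\subset E_1$ is a $KK$-equivalence and $[e_1]=0$. Likewise $E_2$ is $KK$-equivalent to $A_2\oplus\C e_2$, and $E_3$ to $\C1_3\oplus\C e_3$.

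Choose nonzero projections $y,z\in A_1\subset E_1$ with $[y]=-[1_1]$ and $[z]=0$. Consider the relations
\begin{align*}
&R_1:\ e_1\approx1_3\oplus y, &&R_2:\ e_2\approx1_2,\\
&R_3:\ e_3\approx1_3\oplus z, &&R_4:\ 1_3\approx1_2 .
\end{align*}
By Lemma \ref{model}, $C_1=(E_1\oplus E_3)\langle R_1,R_3\rangle$ and $C_2=E_2\langle R_2\rangle$ are Kirchberg algebras.

The classes attached to $R_1$ and $R_3$ are $[1_1]-[1_3]$ and $[e_3]-[1_3]$. So for $C_1$ the first map of Lemma \ref{formal}(iii) is injective, and its image is a complement of $KK^*(Y,A_1)$. Thus $A_1\subset C_1$ induces isomorphisms on $KK^*(Y,\cdot)$ for all separable $Y$, which means that it is a $KK$-equivalence. Since $[1_1]=[1_3]$ in $K_0(C_1)$, Theorem \ref{KP} gives $1_3C_11_3\cong A_1$. In the same way $C_2\cong A_2$. Let
$$\fB=(E_1\oplus E_2\oplus E_3)\langle R_1,R_2,R_3,R_4\rangle=(C_1\oplus C_2)\langle R_4\rangle .$$
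By Lemma \ref{formal}(ii) and \eqref{matrix} we have $1_3\fB1_3\cong A_1*A_2$.

Now we apply Lemma \ref{formal}(i) three times.

(a) In $C_1$ we have $1_3\sim1_3\oplus z$. So $R_1,R_3,R_4$ imply $1_2\sim1_2\oplus z$, and we may replace $R_2$ by $R_2':\ e_2\approx1_2\oplus z$.

(b) Using $R_4$ we may replace $R_1$ by $R_1':\ e_1\approx1_2\oplus y$.

(c) By Lemma \ref{model}, $C=(E_1\oplus E_2)\langle R_1',R_2'\rangle$ is a Kirchberg algebra, so $1_2\oplus z\sim1_2$ in $C$. Hence $R_1',R_2',R_4$ imply $1_3\oplus z\sim1_3$, and we may replace $R_3$ by $R_3':\ e_3\approx1_3$.

The algebra $E_3\langle R_3'\rangle$ is universally generated by a sequence of isometries with orthogonal ranges, so it is $\cO_\infty$. Thus $\fB\cong(C\oplus\cO_\infty)\langle R_4\rangle$ by an isomorphism fixing $1_3$. Cutting by $1_3$ we obtain $A_1*A_2\cong(1_2C1_2)*\cO_\infty$.

If $A_2=C(\T)$, omit $E_2$ and $R_2$, and let $R_4$ be $1_3\approx1_3$. Again $1_3\fB1_3\cong A_1*A_2$. Since $1_3\sim1_1$ in $C_1$, we may replace $R_4$ by $1_3\approx1_1$. Steps (b) and (c) then apply with $1_1$ in place of $1_2$ and with $C=E_1\langle R_1'\rangle$.
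\end{proof}

\section{Deforming Isomorphisms and Counting Moves}

In this section $B$ is any unital $C^*$-algebra and $\fB=B\langle s_1\approx t_1,\dots,s_r\approx t_r\rangle$. Projections and morphisms over $B$ will be called \emph{constant}. A \emph{move} is an isomorphism
$$1_f\oplus u_e:\ f\oplus s_e\to f\oplus t_e$$
or its inverse, where $f$ is a constant projection. The move is \emph{bare} if $f=0$. We will deform every isomorphism into a product of constants and moves. For $\fB=B\langle1\approx1\rangle$ we will then show that the signed number of bare moves is an invariant.

A morphism $g:p\to q$ is left invertible if and only if it is injective in every representation. (If $g^*g$ is not invertible, take a state vanishing on it.) In that case its cokernel $q-g(g^*g)^{-1}g^*$ depends continuously on $g$. So along a path of left invertible morphisms the class of the cokernel is constant, and if one of them is invertible, all are. Taking adjoints gives the same statements for kernels of right invertible morphisms, which we call surjective.

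\begin{defi}
Let $p,q$ be constant projections. A circuit from $p$ to $q$ consists of the following data:
\begin{enumerate}
\item morphisms $w_k:I_k\to O_k$, $1\le k\le n$, called gates, each equal to $u_{e(k)}^{\varepsilon_k}$ for some $e(k)$ and $\varepsilon_k=\pm1$;
\item constant morphisms $a_k:P_{k-1}\to I_k$, where $P_k=p\oplus O_1\oplus\dots\oplus O_k$;
\item a constant morphism $c:P\to q$, where $P=P_n$.
\end{enumerate}
We regard $a_k$ as defined on $P$, and write $o_k:P\to O_k$ for the coordinate maps. A solution $x$ of the equations $o_kx=w_ka_kx$, $1\le k\le n$, is uniquely determined by its $p$-coordinate $\xi$, which is arbitrary. The morphism $g:p\to q$ over $\fB$ given by $g\xi=cx$ is the value of the circuit.
\end{defi}

Joining circuits in parallel and in series shows that values are closed under sums and compositions. They include the constants and the $u_e^{\pm1}$, so they are dense among all morphisms $p\to q$ over $\fB$.

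Put $(\alpha_k,\beta_k)=(a_k,o_k)$ if $\varepsilon_k=1$, and $(\alpha_k,\beta_k)=(o_k,a_k)$ if $\varepsilon_k=-1$. The equations become $\beta_kx=u_{e(k)}\alpha_kx$. A \emph{certificate} is a Hermitian matrix $H\in\M_n(\C)$, with $H_{jk}=0$ unless $e(j)=e(k)$, for which the constant morphism
$$F(H)=c^*c+\sum_{j,k}H_{jk}(\beta_j^*\beta_k-\alpha_j^*\alpha_k):P\to P$$
is positive and invertible. Certificates form a convex set, open among the Hermitian matrices with these zero entries. The next lemma is a form of the S-procedure of control theory. Its proof is the separation argument used for noncommutative Positivstellens\"atze, as in \cite{HMP04}.

\begin{lemma}\label{cert}
A circuit with a left invertible value has a certificate.
\end{lemma}

\begin{proof}
Otherwise the affine space of all $F(H)$ misses the open cone of positive invertible elements. By the Hahn--Banach theorem there is a state $\omega$ on the algebra of constant endomorphisms of $P$ with $\omega(F(H))\le0$ for all $H$. Then $\omega(c^*c)=0$, and $\omega(\beta_j^*\beta_k)=\omega(\alpha_j^*\alpha_k)$ whenever $e(j)=e(k)$.

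The GNS construction gives a representation of $B$ and a unit vector $x$ in the range of $P$ which implements $\omega$. For each $e$, the rule $\alpha_kx\mapsto\beta_kx$, for $e(k)=e$, defines an isometry between finite dimensional subspaces of the ranges of $s_e$ and $t_e$. After adding a faithful representation of $B$ of large infinite multiplicity, it extends to a unitary between these ranges. In the resulting representation of $\fB$ the vector $x$ is a nonzero solution with $cx=0$. So the value is not injective there, a contradiction.
\end{proof}

Let $\Delta_k=\det(H_{ij})_{i,j\ge k}$ and $\Delta_{n+1}=1$. Call $H$ \emph{generic} if no $\Delta_k$ vanishes. Generic certificates are dense among all certificates. Completing squares from the last index down, a generic $H$ is uniquely written as
$$H=L^*\operatorname{diag}(d_1,\dots,d_n)L,\qquad d_k=\Delta_k/\Delta_{k+1},$$
where $L$ is lower triangular with ones on the diagonal, and $L_{kj}=0$ unless $e(j)=e(k)$. Replace $\alpha_k$ and $\beta_k$ by $\sum_jL_{kj}\alpha_j$ and $\sum_jL_{kj}\beta_j$. This adds to $a_k$ and to $o_k$ morphisms factoring through $P_{k-1}$, and it does not change the solutions. So, after a triangular change of coordinates in $P$, we again have a circuit, with the same gates and the same value.

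For this new circuit put $(b_k,b_k')=(\beta_k,\alpha_k)$ if $d_k>0$, and $(b_k,b_k')=(\alpha_k,\beta_k)$ if $d_k<0$. Then
\begin{equation}\label{diag}
F(H)=c^*c+\sum_k|d_k|\,(b_k^*b_k-b_k'^{\,*}b_k').
\end{equation}
The $k$-th gate is \emph{active} if $\varepsilon_kd_k<0$, in which case $b_k=a_k$. Otherwise it is \emph{passive}, and $b_k=o_k$. By \eqref{diag}, in every representation
\begin{equation}\label{zero}
cx=0\ \text{ and }\ \|b_kx\|\le\|b_k'x\|\text{ for all }k\quad\Longrightarrow\quad x=0 .
\end{equation}

\begin{lemma}\label{coker}
Let $g$ be the value of a circuit with a generic certificate. Then $g$ and the constant morphism $\Lambda=(b_1,\dots,b_n,c)$ are left invertible, and their cokernels are equivalent over $\fB$. In particular, if $g$ is invertible, then so is $\Lambda$.
\end{lemma}

\begin{proof}
Let $y_k=w_k$ for passive gates and $y_k=w_k^*$ for active ones. By \eqref{zero} the morphisms
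$$\Lambda_t=(b_1-ty_1b_1',\dots,b_n-ty_nb_n',c),\qquad0\le t\le1,$$
are left invertible. We have $\Lambda_0=\Lambda$. Up to unitaries, the first $n$ rows of $\Lambda_1$ are the $o_k-w_ka_k$. Together with $\xi$ they form a triangular system of coordinates on $P$. Hence $\Lambda_1$ becomes $1\oplus g$ after composition with isomorphisms on both sides.
\end{proof}

\begin{prop}\label{factor}
(i) The cokernel of a left invertible morphism over $\fB$ between constant projections is equivalent to a constant projection.

(ii) Every isomorphism over $\fB$ between constant projections is homotopic to a composition of constant isomorphisms and moves.

(iii) If $B$ is separable, $V(\fB)$ is the quotient of $V(B)$ by the relations $[s_e]=[t_e]$.
\end{prop}

\begin{proof}
In (i) and (ii) we may assume by density that the morphism $g:p\to q$ is the value of a circuit with $n$ gates, put in the form \eqref{diag}. Then (i) follows from Lemma \ref{coker}.

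We prove (ii) by induction on $n$. For $n=0$, $g$ is constant. If the first gate is passive, replace the first equation by $o_1x=tw_1a_1x$, $0\le t\le1$. By \eqref{zero} the resulting morphisms $g_t:p\to q$ are left invertible. Since $g_1=g$, they are invertible, and $g_0$ is the value of a circuit with $n-1$ gates.

If the first gate is active, then $a_1=b_1:p\to I_1$ is surjective, because $\Lambda$ is invertible. Up to a constant isomorphism, $p=f\oplus I_1$ and $a_1$ is the second coordinate. Define $g_t:f\oplus O_1\to q$ by $g_t(\zeta,\eta)=cx$, where $x$ has $p$-coordinate $(\zeta,tw_1^*\eta)$, has $o_1x=\eta$, and satisfies the equations of the other gates. By \eqref{zero} each $g_t$ is left invertible, and $g=g_1\circ(1_f\oplus w_1)$. So all $g_t$ are invertible, and again $g_0$ has a circuit with $n-1$ gates.

(iii) By Lemma \ref{formal}(iii), $K_0(B)\to K_0(\fB)$ is onto. So for each projection $h$ over $\fB$ there are constant $p,q$ with $h\oplus p\sim q$. By (i), $h$ is equivalent to a constant projection. By (ii), the stated relations account for all equivalences between constant projections.
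\end{proof}

{\em Note:} The ring theoretic model for (iii) is Bergman's theorem (\cite{B74}). Whether it persists for $C^*$-algebras was asked, for separated graphs, in \cite{AG11}.

\begin{prop}\label{count}
Let $\fB=B\langle1\approx1\rangle$, with adjoined unitary $u$. To each isomorphism $g$ over $\fB$ between constant projections one can assign an integer $\nu(g)$, so that:
\begin{enumerate}
\item $\nu$ is homotopy invariant and $\nu(g'g)=\nu(g')+\nu(g)$;
\item $\nu(u)=1$, and $\nu(g)=0$ for constant $g$;
\item $\nu(1_f\oplus g)=0$ for every nonzero constant projection $f$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a circuit with an invertible value and a generic certificate $H$. If the $k$-th gate is active, then $(b_1,\dots,b_k)$ factors through a morphism $\Psi_k$ defined on $P_{k-1}$. It is surjective by Lemma \ref{coker}. Call the gate \emph{bare} if it is active and $\Psi_k$ is invertible, and put
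$$\nu=\sum_{k\text{ bare}}\varepsilon_k .$$
This number does not involve $c$. It is locally constant on the set of generic certificates, because kernels of surjections vary continuously.

{\em Step 1: $\nu$ does not depend on $H$.} The $\Delta_k$ are distinct irreducible polynomials on the space of all Hermitian matrices. So the matrices at which two of them vanish form a real algebraic set of codimension at least two. Removing this set from the convex open set of certificates leaves a connected set. Hence it is enough to show that $\nu$ is constant on the generic matrices near a certificate $H_0$ at which exactly one minor vanishes.

This minor cannot be $\Delta_1$. Otherwise $L$ and the $d_k$ are defined and continuous near $H_0$, and \eqref{diag} holds at $H_0$ with $d_1=0$. Then $(b_2,\dots,b_n,c)$ is left invertible at $H_0$, and so at nearby generic $H$. This is impossible, since it is obtained from the invertible $\Lambda$ by deleting a row with nonzero target.

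So suppose $\Delta_{k+1}(H_0)=0$, where $1\le k<n$. For $H$ near $H_0$ complete the squares as before, but treat the indices $k,k+1$ as one block. This gives a triangular change of the $\alpha_j,\beta_j$, nonzero numbers $d_j$ for $j\ne k,k+1$, and a Hermitian $2\times2$ block $W$, all continuous in $H$. From now on $\alpha_j,\beta_j,a_j,o_j$ denote the morphisms so changed. We have
$$\tau:=W_{22}=\Delta_{k+1}/\Delta_{k+2},\qquad \det W=\Delta_k/\Delta_{k+2}\neq0 .$$
As $\tau=0$ at $H_0$, we have $W_{21}\ne0$ and $\det W<0$ near $H_0$. For $\tau\ne0$ put $\delta=\tau/W_{21}$. The Hermitian form of $W$ at $(\lambda,\mu)\in\C^2$ is then
$$\frac{\det W}{\tau}\,|\lambda|^2+\tau\,|\mu+\delta^{-1}\lambda|^2 .$$
So $d_k$ and $d_{k+1}$ have opposite signs, and up to nonzero scalar factors
$$(b_k,b_{k+1})=\begin{cases}(\alpha_k,\ \beta_k+\delta\beta_{k+1}),&\tau>0,\\ (\beta_k,\ \alpha_k+\delta\alpha_{k+1}),&\tau<0 .\end{cases}$$
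Thus, up to scaling and reordering its rows, $\Lambda$ tends as $H\to H_0$ to the morphism $\Lambda^0$ with rows $\alpha_k$, $\beta_k$, $c$ and $b_j$ for $j\ne k,k+1$. If $\Lambda^0x=0$ in some representation, the block $W$ contributes nothing to $\langle F(H_0)x,x\rangle$, since $W_{22}=0$. The other terms are nonpositive, so $x=0$. Hence $\Lambda^0$ is left invertible. Being a limit of invertible morphisms, it is invertible.

It follows that any set of rows of $\Lambda^0$ is surjective. So for $j\ne k,k+1$ the $j$-th gate is bare either for all generic $H$ near $H_0$, or for none. Next, let $\Psi=(b_1,\dots,b_{k-1},a_k)$, computed at $H_0$ and regarded as a surjection defined on $P_{k-1}$. If the $k$-th gate is active, $\Psi_k$ is close to $\Psi$. If the $(k+1)$-st gate is active, then $\Psi_{k+1}$ is, up to scaling and reordering, close to $(\Psi,o_k)$. This is $\Psi\oplus1$ in triangular coordinates on $P_k$. Therefore an active gate among these two is bare exactly when $\Psi$ is invertible.

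Finally, both $d_k$ and $d_{k+1}$ change sign with $\tau$. If $\varepsilon_k=\varepsilon_{k+1}$, exactly one of the two gates is active for either sign of $\tau$, and the contribution to $\nu$ is the same. If $\varepsilon_k=-\varepsilon_{k+1}$, both are active for one sign and neither for the other, and the contribution is always $0$. This completes Step 1.

{\em Step 2: $\nu$ depends only on the homotopy class of the value.} Take two circuits from $p$ to $q$ with values $g,g'$ and outputs $c,c'$. Suppose that $(1-t)g+tg'$ is invertible for $0\le t\le1$. Join the circuits in parallel, listing the gates of the first one first, and use the output $(1-t)c+tc'$. A certificate for one value of $t$ serves for nearby values. So by Lemma \ref{cert} and Step 1 the number $\nu$ does not depend on $t$.

For $t=0$ start with a generic certificate of the first circuit. For the gates of the second circuit add, one after another, terms $h_k(o_k^*o_k-a_k^*a_k)$ with $h_k>0$ sufficiently small. The result is a generic certificate of the joined circuit. The added gates are passive, and their $b_k$ are coordinates which the first circuit does not use. Hence they do not affect which gates are bare, and $\nu$ is the number of the first circuit. The same argument at $t=1$ gives the number of the second one. By density, $\nu$ extends uniquely to a locally constant function on all isomorphisms $p\to q$.

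{\em Step 3: the remaining properties.} Join in series circuits for $g$ and $g'$ with generic certificates $H$ and $H'$. If $F(H')\ge\eta>0$, then $\eta H\oplus H'$ is a generic certificate for the joined circuit. Indeed, its form dominates $\eta(F(H)\oplus1)$, where $1$ acts on the gate coordinates of the second circuit. The gates of the first circuit keep their $\Psi_k$. For a gate of the second circuit, $\Psi_k$ is replaced by $(1\oplus\Psi_k)(\Lambda\oplus1)$, where $\Lambda$ belongs to the first circuit and is invertible. This proves (1).

A constant has a circuit without gates. For $u$ take one gate, $a_1=1$, $c=o_1$ and $H=-\frac12$; the gate is bare. This proves (2). A circuit and a certificate for $g$ serve also for $1_f\oplus g$, and then $f$ lies in the kernel of every $\Psi_k$. This proves (3).
\end{proof}

\section{The General Case}

We first recover the number of factors in the purely infinite case.

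\begin{defi}
For a unital $C^*$-algebra $A$ let $\cN(A)$ be the subgroup of the group $\GL(A)$ of invertible elements generated by the component of the identity and by all $v$ with $vs=s$ for some isometry $s\in A$. Let $d(A)$ be the rank of the group of homomorphisms $\GL(A)\to\Z$ vanishing on $\cN(A)$.
\end{defi}

A unital $*$-homomorphism $A\to A'$ maps $\cN(A)$ into $\cN(A')$. So it pulls back these homomorphisms, and homotopic maps do so in the same way. Thus $d$ is a homotopy invariant.

\begin{prop}\label{number}
If $A_1,\dots,A_m$ are unital, simple and purely infinite, then $d(A_1*\dots*A_m)=m-1$.
\end{prop}

\begin{proof}
Let $B=A_1\oplus\dots\oplus A_m$ and let $\fB$ be the algebra \eqref{matrix}. Denote the adjoined elements by $u_j:1_1\to1_j$, $2\le j\le m$, and put $u_1=1_1$. The free product is $A=1_1\fB1_1$. Every nonzero constant projection is full and properly infinite over $\fB$.

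{\em The upper bound.} Let $p=(p_1,\dots,p_m)$ be a constant projection with $p_i\ne0$. An \emph{$i$-marking} of $p$ is a constant isometry $\iota:1_i\to p$ with $\iota\iota^*\ne p_i$. Markings exist. Any two $i$-markings satisfy $\iota'=c\iota$ for a constant automorphism $c$ of $p$ homotopic to the identity. To see this, choose $v$ implementing $p_i-\iota\iota^*\sim p_i-\iota'\iota'^*$ over $A_i$, and put $c=\iota'\iota^*+v+(p-p_i)$. Multiplying $v$ by a unitary of its initial corner, we can make the $K_1$-class of $c$ zero.

Fix isometries $\sigma_1,\dots,\sigma_m\in A_1$ with orthogonal ranges whose sum is not $1_1$. Let $p$ be constant and equivalent to $1_1$ over $\fB$. Choose an $i$-marking $\iota_{p,i}$ for each $i$ with $p_i\ne0$. The projections $p-\sum\iota_{p,i}\iota_{p,i}^*$ and $1_1-\sum\sigma_i\sigma_i^*$, with sums over these $i$, are constant and nonzero. They have the same class in $K_0(\fB)$, so they are equivalent. Hence there is an isomorphism $h_p:p\to1_1$ with $h_p\iota_{p,i}=\sigma_iu_i^*$ for all these $i$.

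Let $\theta:\GL(A)\to\Z$ be a homomorphism vanishing on $\cN(A)$. For an isomorphism $g:p\to q$ between such projections put $\tilde\theta(g)=\theta(h_qgh_p^{-1})$. Then $\tilde\theta$ is additive and homotopy invariant, and it agrees with $\theta$ on $\GL(A)$.

Suppose that $g$ carries some $i$-marking of $p$ to an $i$-marking of $q$. After composing $g$ on both sides with automorphisms homotopic to the identity, we have $g\iota_{p,i}=\iota_{q,i}$. Then $h_qgh_p^{-1}\sigma_i=\sigma_i$, so $\tilde\theta(g)=0$. This applies to constant unitaries, and hence $\tilde\theta$ vanishes on constant isomorphisms. It applies also to a move with $f\neq0$, by taking a marking of $f$. By Proposition \ref{factor}(ii), the additive map $\theta\mapsto(\tilde\theta(u_2),\dots,\tilde\theta(u_m))$ is injective. Thus $d(A)\le m-1$.

{\em The lower bound.} Let $C=A_1\otimes_{\min}\dots\otimes_{\min} A_m$ and $\mathfrak C=C\langle1\approx1\rangle$, with $u$ and $\nu$ as in Proposition \ref{count}. We claim that $\nu$ vanishes on $\cN(\mathfrak C)$. Let $vs=s$ with $s$ an isometry. By Proposition \ref{factor}(i), $s$ extends to an isomorphism $h:1\oplus q\to1$ with $q$ constant. The matrix $h^{-1}vh$ is triangular with first diagonal entry $1$. So it is homotopic to some $1\oplus v'$, and $\nu(v)=0$.

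For $2\le j\le m$ define $\pi_j:\fB\to\M_m(\mathfrak C)$ by
$$\pi_j(a)=e_{ii}\otimes a\ \ (a\in A_i),\qquad\pi_j(u_j)=e_{j1}\otimes u,\qquad\pi_j(u_l)=e_{l1}\otimes1\ \ (l\ne j).$$
It restricts to a unital map $A\to\mathfrak C$, so $\theta_j=\nu\circ\pi_j$ is a homomorphism on $\GL(A)$ vanishing on $\cN(A)$. By Proposition \ref{count}, $\nu\circ\pi_j$ equals $\pm1$ on the bare moves $u_j^{\pm1}$. It vanishes on all other moves and on constants.

Let $z_i\in A_i$ be a nonzero projection with $[z_i]=0$, so that $1_i\sim z_i\oplus1_i$. For $2\le l\le m$ let $g_l\in\GL(A)$ be the composition
\begin{multline*}
1_1\cong z_1\oplus1_1\to z_1\oplus1_l\cong z_1\oplus z_l\oplus1_l\to z_1\oplus z_l\oplus1_1\\
\cong z_l\oplus1_1\to z_l\oplus1_l\cong1_l\to1_1 ,
\end{multline*}
where $\cong$ denotes a constant isomorphism and each arrow is a move using $u_l^{\pm1}$. Only the last move is bare, so $\theta_j(g_l)=-\delta_{jl}$. Thus $\theta_2,\dots,\theta_m$ are independent.
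\end{proof}

In the finite case no move can start at a proper subprojection of a unit, and this keeps the factors apart. Nuclearity plays no role here.

\begin{prop}\label{finite}
Let $A_1,\dots,A_m,A_1',\dots,A_n'$ be separable unital $C^*$-algebras of real rank zero and stable rank one, all different from $\C$. Suppose that
$$A=A_1*\dots*A_m*C(\T)^{*k}\quad\text{and}\quad A'=A_1'*\dots*A_n'*C(\T)^{*l}$$
are homotopy equivalent. Then $m=n$ and $k=l$, and after a renumbering $A_i$ and $A_i'$ have isomorphic invariants $(K_0,K_0^+,[1],K_1)$.
\end{prop}

\begin{proof}
Put $A_i=C(\T)$ for $m<i\le m+k$, and use \eqref{matrix} for all $m+k$ factors. Stable rank one implies that $V(A_i)=K_0(A_i)^+$, that $[1_i]$ has infinite order, and that $\GL(A_i)\to K_1(A_i)$ is onto (see \cite{Ri83}). By Lemma \ref{formal}(iii), each $K_0(A_i)$ embeds in $K_0(A)$, and $K_1(A)=\bigoplus_iK_1(A_i)$. By Proposition \ref{factor}(iii), $V(A)$ is the quotient of $\bigoplus_iV(A_i)$ by the relations $[1_i]=[1_j]$. By cancellation, the only elements of this direct sum which represent $[1_A]$ are the $[1_i]$.

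Let $\Sigma\subset V(A)$ be the set of $x\neq0$ such that $x+x'=[1_A]$ for some $x'\ne0$. Define $\Sigma_i\subset V(A_i)$ in the same way. By the above, $\Sigma$ is the union of the $\Sigma_i$. The union is disjoint, because no relation can be applied to an element of $\Sigma_i$. The set $\Sigma_i$ is nonempty exactly for $i\le m$. Make $\Sigma$ into a graph by joining $x$ and $y$ when $x+y\le[1_A]$. Joined elements lie in the same $\Sigma_i$.

For $i\le m$ the monoid $V(A_i)$ has the Riesz decomposition property (\cite{Z90}). Let $x,y\in\Sigma_i$ with $x+x'=y+y'=[1_i]$. Then there is a nonzero $z\le x$ which lies below $y$ or below $y'$. It is joined to $x'$, and to $y'$ or $y$. Hence $x$ and $y$ are connected in the graph. So $\Sigma_1,\dots,\Sigma_m$ are the connected components of $\Sigma$. By Riesz decomposition again, $\Sigma_i$ generates $V(A_i)$. Therefore $m$ and the ordered groups with unit $K_0(A_i)$ are determined by $(V(A),[1_A])$.

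Let $G_i\subset K_1(A)$ be generated by the classes of automorphisms of projections $p$ with $[p]\in\Sigma_i$. We claim that $G_i=K_1(A_i)$. We may take $p$ to be a proper subprojection of $1_i$. No move starts at a projection equivalent to $p$ over $\bigoplus_jA_j$. So by Proposition \ref{factor}(ii) each automorphism of $p$ is homotopic to a constant one, and $G_i\subset K_1(A_i)$. Conversely, let $g\in\GL(A_i)$. Since $pA_ip$ has stable rank one, a small perturbation makes $pgp$ invertible in $pA_ip$. Gaussian elimination then deforms $g$ into a direct sum of automorphisms of $p$ and $1_i-p$. This proves the claim.

A homotopy equivalence $A\to A'$ induces an isomorphism of $(V(A),[1])$ onto $(V(A'),[1])$, so it matches the components of $\Sigma$ with those of $\Sigma'$. It maps each $G_i$ into the corresponding $G_i'$, and its homotopy inverse maps $G_i'$ into $G_i$. Thus $m=n$ and the invariants of the factors agree. Finally, $k$ is the rank of $K_1(A)/\sum_{i\le m}G_i$, so $k=l$.
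\end{proof}

{\em Proof of Theorem \ref{main}:}

(I) Applying Proposition \ref{two} $m-1$ times, we get $A\cong D*\cO_\infty^{*(m-1)}$ with $D$ a Kirchberg algebra. The unital inclusion $\C\subset\cO_\infty$ is a $KK$-equivalence. So, by Theorem \ref{MV}, is the inclusion of $D$ in $D*\cO_\infty^{*(m-1)}$. Hence $D$ is unitally $KK$-equivalent to $A$, and it is unique by Theorem \ref{KP}. In the same way $A'\cong D'*\cO_\infty^{*(n-1)}$.

If (3) holds, then $D\cong D'$ by Theorem \ref{KP}, and (1) follows. Clearly (1) implies (2). If (2) holds, then $A$ and $A'$ are unitally $KK$-equivalent, and Proposition \ref{number} gives $m-1=d(A)=d(A')=n-1$.

(II) Clearly (3$'$) implies (1) and (1) implies (2). By Proposition \ref{finite} and Theorem \ref{EL}, (2) implies (3$'$). \qed

\end{document}
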